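\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calA}{\mathcal A}
\newcommand{\calG}{\mathcal G}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfK}{\mathsf K}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dCN}{d_{\rm CN}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Universality of Critical Random-Cluster Models\\ on All Isoradial Graphs}
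\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hansen and Manolescu recently showed that the critical random-cluster model with cluster-weight $q\in[1,4]$ has the same large-scale geometry on all bi-periodic isoradial graphs, and predicted that periodicity is not needed. We prove this for every isoradial graph, with no assumption on its angles or on the arrangement of its tracks. The rate of convergence is polynomial, with constants that depend only on $q$. Uniqueness of the infinite-volume measure and the box-crossing property follow in the same generality.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

A critical lattice model is expected to forget its lattice at large scales. Isoradial graphs are a natural place to test this. Each of them carries a random-cluster model whose weights are read off the embedding, and the star-triangle transform relates the models on different graphs, as in Baxter's theory of $Z$-invariance \cite{Bax}. For $q=2$ one may also use discrete holomorphicity \cite{CS}.

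Grimmett and Manolescu \cite{GM} used the star-triangle transform to prove crossing estimates for percolation on isoradial graphs having the bounded angles and square grid properties. Duminil-Copin, Li and Manolescu \cite{DLM} treated general $q$ on bi-periodic graphs. The step from crossing estimates to the loops themselves was made by Duminil-Copin, Kozlowski, Krachun, Manolescu and Oulamara \cite{Rot}, who proved rotational invariance and universality among isoradial rectangular lattices, uniformly in their angle. Hansen and Manolescu \cite{HM} then reached all bi-periodic isoradial graphs, with a polynomial rate whose exponent depends on the graph.

The authors of \cite{HM} expect their theorem to hold for all isoradial graphs. They point to two obstacles: rhombi may be arbitrarily flat, and the tracks need not have any large-scale order. This paper removes both.

\subsection{Main Result}

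Consider a locally finite, side-to-side tiling of the plane by unit rhombi, and colour its vertices alternately primal and dual. The diagonals joining primal vertices form an \textbf{isoradial graph} $\bbG$. We study the random-cluster model on $\bbG$ with the isoradial weights recalled in Section~\ref{sec:model}, and write $\phi_{\delta\bbG}$ for its infinite-volume measure after rescaling by $\delta$.

A configuration is encoded by the oriented loops separating its primal and dual clusters. Two loops are compared in the uniform distance, modulo orientation-preserving reparametrisation. Two configurations are at \textbf{Camia-Newman distance} at most $\eps$ if every loop of either one that lies in the disc of radius $1/\eps$ is within $\eps$ of a loop of the other. For two measures, $\dCN$ is the infimum of those $\eps$ for which some coupling achieves this with probability greater than $1-\eps$.

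\begin{thm}\label{thm:main}
Fix $q\in[1,4]$. There exist $c,C>0$, depending only on $q$, such that every isoradial graph $\bbG$ has a unique infinite-volume measure and, for all $\delta\le1$,
\[
\dCN\big(\phi_{\delta\bbG},\phi_{\delta\sqrt2\bbZ^2}\big)\le C\delta^c .
\]
\end{thm}

This covers, for instance, Penrose tilings and tilings whose angles accumulate at $0$. The graph may also change with $\delta$. We work in the full plane and make no claim about domains with boundary.

\begin{cor}
For $q\in[1,4]$, all isoradial graphs have the strong RSW property (Section~\ref{sec:model}), with constants depending only on $q$.
\end{cor}

\begin{proof}
If $K$ is large, then on the square lattice a loop in $\La_{Kn/2}\setminus\La_{2n}$ surrounds the origin with probability at least $9/10$; here $\La_n=[-n,n]^2$. Theorem~\ref{thm:main}, applied to the translates of $\bbG$, gives criterion \eqref{eq:crit} below.
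\end{proof}

Theorem~\ref{thm:main} also transfers any full-plane scaling limit from the square lattice to all isoradial graphs. For $q=4$, this limit is the nested CLE$_4$, by \cite{Ave} (see \cite[Cor.~1.3]{HM}). For $1\le q<4$, convergence of the square-lattice loops to CLE$_\kappa$, with $\kappa=4\pi/\arccos(-\sqrt q/2)$, is stated in the preprint \cite{OAI}. We use neither result.

We do use the following two theorems. The second serves only to identify one constant, so the dependence of its rate on the graph is harmless.
\begin{itemize}
\item[(A)] \cite[Thm.~1.2]{Rot} For all $\alpha$ and $\delta$, $\dCN(\phi_{\delta\bbZ^2},\phi_{e^{i\alpha}\delta\bbZ^2})\le C\delta^c$.
\item[(B)] \cite[Thm.~1.1]{HM} If $\bbG$ is bi-periodic, then $\dCN(\phi_{\delta\bbG},\phi_{\delta\sqrt2\bbZ^2})\to0$ as $\delta\to0$.
\end{itemize}

\subsubsection*{Structure of the Paper}

From \cite{Rot} we take the idea of recording homotopy classes of loops around mesoscopic clusters, called nails, and of following the extrema of the nails by means of an incipient infinite cluster. The new idea is to keep each nail inside its own small piece of square lattice, and to pass the tracks of $\bbG$ through these pieces one at a time. All fine estimates then take place in a square lattice with a single extra track.

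Section~\ref{sec:background} contains background and some rough estimates valid in all tilings. Section~\ref{sec:passing} computes the effect of passing one track. Section~\ref{sec:lam} deduces that homotopy classes are universal. Section~\ref{sec:final} rules out long thin parts of loops, which homotopy does not detect, and completes the proof.

\section{Background}\label{sec:background}

Throughout, $q\in[1,4]$ is fixed, and $c,C$ are positive constants that depend only on $q$ unless stated otherwise. They may change from line to line. All scales are taken larger than such a constant. An event is \textbf{negligible} if its probability decays faster than any power of the scale at hand, uniformly in the tiling. We identify $\bbR^2$ with $\bbC$ and put $\La_n(x)=x+\La_n$.

\subsection{Rhombic Tilings}

We work with tilings rather than graphs; from now on $\bbZ^2$ is the tiling by unit squares. A \textbf{track} is a maximal chain of rhombi glued along parallel sides, and its angle $\theta\in[0,\pi)$ is the angle of these sides. A \textbf{geodesic} is a path of sides that crosses no track twice. We recall two facts.
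\begin{itemize}
\item In a tiling of the plane or of a convex polygon, any two vertices are joined by a geodesic. The oriented sides of a geodesic lie in an open half-plane \cite{Ken}.
\item Any finite part of a tiling is contained in a tiling of a convex polygon, and in a bi-periodic tiling \cite[Sec.~4]{dT}.
\end{itemize}
For a unit vector $u$, a path of sides is \textbf{$u$-monotone} if its projection on $u^\perp$ is strictly monotone. Such a path is a geodesic. In a convex polygon, it extends to a $u$-monotone path across the polygon. These extended paths are graphs over $u^\perp$, so they can be compared (``ahead'' means in the direction $u$) and have maxima and minima. One may cut the tiling along any of them and insert a track with sides $u$.

A bounded region may be crossed by arbitrarily many tracks. The next lemma shows that the excess is concentrated near one direction.

\begin{lemma}\label{lem:width}
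Let $X$ be a set of vertices of diameter at most $N$. After a rotation, for all $x,y\in X$, the angles $\theta_t$ of the tracks $t$ separating $x$ from $y$ satisfy $\sum_t\sin\theta_t\le11N$.
\end{lemma}

\begin{proof}
Let $A_{xy}$ be this set of tracks and $w_{xy}(\psi)=\sum_{t\in A_{xy}}|\sin(\theta_t-\psi)|$. By the half-plane property, $w_{xy}(\psi_{xy})\le N$ for some $\psi_{xy}$. Choose $u,v\in X$ maximising $n=|A_{uv}|$, and put $\psi=\psi_{uv}$. For each $x\in X$ there is $y\in\{u,v\}$ such that $A_{xy}$ contains half of $A_{uv}$. Summing over the common tracks gives $\frac n2|\sin(\psi-\psi_{xy})|\le2N$. As $|A_{xy}|\le n$, we get $w_{xy}(\psi)\le5N$. The triangle inequality for $w_{\cdot\cdot}(\psi)$ concludes.
\end{proof}

\subsection{The Random-Cluster Model and the Star-Triangle Transform}\label{sec:model}

An edge of length $2\sin(\vartheta/2)$ has weight $p_e$ given by
\[
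\frac{p_e}{1-p_e}=\sqrt q\,\frac{\sin(\varrho(\pi-\vartheta))}{\sin(\varrho\vartheta)},\qquad \varrho=\tfrac1\pi\arccos\tfrac{\sqrt q}2,
\]
with the limiting value for $q=4$. Each rhombus has exactly one open diagonal, primal or dual. Open paths and clusters may be of either type, unless specified. Given all other rhombi and the boundary condition, a diagonal $e$ is closed with probability between $c|e|$ and $C|e|$. So, if $e^*$ is the other diagonal,
\begin{equation}\label{eq:fe}
\bbP[e\text{ open}\mid\text{the rest}]\le\min\big(e^{-c|e|},\,C|e^*|\big).
\end{equation}
Note that $|e||e^*|$ is twice the area of the rhombus.

A \textbf{flip} exchanges the two tilings of a hexagon by three rhombi. It preserves the law of the connections between the vertices of the hexagon \cite{DLM}. We couple the configurations by sampling the three new rhombi conditionally on these connections. This coupling is reversible. It changes the loops by an isotopy inside the hexagon, except that a loop around the central vertex may appear or disappear.

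Bi-periodic tilings have a unique infinite-volume measure and no infinite cluster \cite{DLM}. By \cite[Prop.~2.12]{HM}, the law of the configuration in a finite simply connected patch, and of the boundary condition induced on it, is the same in all extensions having a unique infinite-volume measure. \emph{Finite patches will always carry this law}, and the boundary condition is used to close up their loops on the sphere. These laws are preserved by flips. They are consistent, and so define a measure $\phi_\bbG$ for every tiling of the plane.

The \textbf{strong RSW property} states that, for $n\ge C$, any $Kn\times n$ rectangle is crossed lengthwise by a primal path with probability at least $c(K)$, conditionally on everything at distance at least $n$ from it, and likewise for dual paths. It holds as soon as, for some $K$, all large $n$ and all $x$,
\begin{equation}\label{eq:crit}
\bbP[\text{an open path crosses }\La_{Kn}(x)\setminus\La_n(x)]\le1/4 .
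\end{equation}
Indeed, two consecutive annuli then contain a primal circuit inside a dual one with probability at least $1/2$. So the primal circuit has probability at least $1/2$ under free boundary conditions on $\La_{K^2n}(x)$, and such circuits can be chained by the FKG inequality.

We use its standard consequences \cite{DM} freely. Events in regions separated by annuli of fixed shape are independent up to constant factors (mixing). For $b\ge Ca$, the annulus $\La_b\setminus\La_a$ is crossed by $J$ distinct clusters with probability at most $(a/b)^{cJ}$, under any boundary condition.

The square lattice has the strong RSW property \cite{DST}. Let $\calA(a,b)$ be the event that some primal cluster of the configuration restricted to $\La_b\setminus\La_a$ crosses this annulus and stays in $\{\Im\le a\}$. The half-plane three-arm estimate (\cite{Rot}, see \cite[Prop.~5.12]{Man}) says that on $\bbZ^2$,
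\begin{equation}\label{eq:three}
\bbP[\calA(a,b)]\le C(a/b)^2 .
\end{equation}

\subsection{Tilings Through Prescribed Vertices}

Let $\Theta\subset[0,\pi)$ be a finite set containing $0$ and $\pi/2$. Let $(\be_\theta)$ be the standard basis of $\bbR^\Theta$, and $z:\bbR^\Theta\to\bbC$ the linear map with $z(\be_\theta)=e^{i\theta}$. If $Q\subset\bbR^\Theta$ is a product of intervals with integer ends, the vertices of any tiling of the convex polygon $z(Q)$ lift to integer points of $Q$.

Call $h\in\bbR^\Theta$ \textbf{admissible} if the sequence $(h(\theta))_\theta$ changes sign at most once, zeros being ignored. Equivalently, the non-zero vectors $h(\theta)e^{i\theta}$ lie in an open half-plane. A family of points is \textbf{compatible} if all its differences are admissible. The vertices of a tiling are compatible.

For distinct angles, the existence part of the next lemma is due to Leclerc and Zelevinsky \cite{LZ}. For a single vertex, the connectivity part is in \cite{HS}.

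\begin{lemma}\label{lem:tilings}
Let $X$ be a compatible set of integer points of $Q$. Tilings of $z(Q)$ containing $X$ exist, and any two are related by flips that remove no point of $X$.
\end{lemma}

\begin{proof}
We use induction on $|\Theta|$, the case $|\Theta|=2$ being trivial. Fix $\theta\ne0,\pi/2$ and write $\bar h$ for $h$ without its $\theta$-coordinate. By contracting its tracks of angle $\theta$, a tiling is encoded by a tiling $\bar\bbT$ and an increasing sequence of $e^{i\theta}$-monotone paths $\gamma_k$ in $\bar\bbT$. It contains $h$ exactly when $\bar h$ is a vertex of $\bar\bbT$ which is weakly ahead of $\gamma_k$ for $k\le h(\theta)$ and weakly behind it for $k>h(\theta)$.

For existence, take $\bar\bbT$ containing $\bar X$. Given $h,h'\in X$ with $h(\theta)>h'(\theta)$, we claim that some path $\gamma_{hh'}$ has $\bar h$ weakly ahead and $\bar h'$ weakly behind. Try any path through $\bar h'$. If it fails, inserting a track along it shows that $\bar h-\bar h'-\be_\theta$ is admissible. So is $\bar h-\bar h'+\be_\theta$, by assumption. Hence the sides of a geodesic from $\bar h'$ to $\bar h$ all point to the same side of $\bbR e^{i\theta}$, and it extends to a monotone path through both vertices. Now take
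$\gamma_k=\min_{h(\theta)\ge k}\max_{h'(\theta)<k}\gamma_{hh'}$.

For fixed $\bar\bbT$, two valid sequences can be moved to their minimum one rhombus at a time, and each move is an allowed flip. It remains to lift a flip of $\bar\bbT$ at a vertex $v\notin\bar X$. As $v$ has degree three, a path through $v$ follows two sides of a rhombus, and can be pushed off $v$ across that rhombus. This keeps the sequence valid. Once no path visits $v$, the flip lifts.
\end{proof}

\subsection{Sweeping a Track}

Take two ordered $u$-monotone paths across a tiled convex polygon, with no side parallel to $u$ between them. One passes from the first to the second by crossing one rhombus at a time. If a track is inserted along the first path, each move is a flip. We call this sequence of flips a \textbf{sweep}; such moves are the basic tool of \cite{GM}. Write $\omega_0,\omega_1,\dots$ for the coupled configurations and $\bar\omega$ for the union of their open diagonals.

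The swept region is translated by $\pm u$, so each of its vertices has an \emph{old} and a \emph{new} copy. The flip across a rhombus removes the old copy of one corner $v$, and creates the new copy of the opposite corner $v'$. The three diagonals at the removed vertex lead to the old $v'$ and to two new vertices. We call $vv'$ the \emph{forward diagonal} of $v$. Its state is untouched until this flip. New vertices are never removed, and a sweep read backwards is a sweep.

\begin{lemma}\label{lem:sweep}
Let $\ell=\log^2L$. Outside a negligible event, the following hold for all times $t,t'$.
\begin{itemize}
\item[(i)] If $v\in\La_L$ belongs to a cluster of $\omega_t$ of diameter at least $C\ell$, then an $\bar\omega$-path of diameter at most $C\ell$ joins $v$ to a vertex present at time $t'$.
\item[(ii)] If two vertices present at time $t$ are joined by an $\bar\omega$-path in $\La_L$, then they are joined by an $\omega_t$-path within distance $C\ell$ of it.
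\end{itemize}
\end{lemma}

\begin{proof}
A \emph{run} is a path of consecutive open forward diagonals. A run of length $\ell$ contains diagonals of total length at least $1$ that are open and followed by a run of length $\ell/2$. By \eqref{eq:fe}, the expected total length of such diagonals in $\La_{3L}$ is at most $CL^2e^{-c\ell}$. We may thus assume that no run of length $\ell$ meets $\La_{2L}$ in the first configuration, nor, for the reversed sweep, in the last.

For (i), suppose by symmetry that $t'>t$, and follow the run from $v$. We are done if we meet a vertex that is present at time $t'$, or that is joined to a new vertex when it is removed. Otherwise the run ends at a vertex $w$ that is isolated when removed. The cluster then vanishes without ever containing a new vertex, so all its vertices lead to $w$ by runs. This contradicts the bound on its diameter.

For (ii), reroute the path through the flips before time $t$, in order. An old vertex is added to it only as the end of an open forward diagonal starting on the path. A new vertex is added only within distance $2$ of an old vertex of the path. So the path moves by at most $\ell+2$. Then treat the flips after time $t$ in the same way, in reverse order.
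\end{proof}

\begin{lemma}\label{lem:onetrack}
Let $\bbH$ be obtained by inserting one track in $\bbZ^2$. The following hold uniformly in the angle and the position of the track.
\begin{itemize}
\item[(i)] $\bbH$ has the strong RSW property.
\item[(ii)] The bound \eqref{eq:three} holds in $\bbH$ for $a\ge\log^3b$. It holds for all $a\ge C$ if the cluster is also required to stay in a lower half-plane at distance at least $2$ from the track.
\item[(iii)] In both cases, requiring a second primal crossing cluster reduces the bound to $C(a/b)^{2+c}$.
\end{itemize}
\end{lemma}

\begin{proof}
Any bounded part of $\bbH$ is obtained from $\bbZ^2$ by one sweep, so Lemma~\ref{lem:sweep}(i) gives \eqref{eq:crit}. By both parts of that lemma, $\calA(a,b)$ in $\bbH$ implies $\calA(4a,b/4)$ in $\bbZ^2$, up to a negligible event. The second event in (ii) has the same probability as in $\bbZ^2$.

For (iii), let $Z$ count the clusters realising the event. Given one of them, another crossing has probability at most $\pi=(a/b)^c$. Hence the event in (iii) has probability at most $\pi\bbE Z$, and for the same reason $\bbE Z\le\bbP[Z\ge1]+\pi\bbE Z$.
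\end{proof}

In a general tiling, our substitute for RSW theory is the following.

\begin{lemma}\label{lem:arm}
Let $I$ be a geodesic with at most $k$ sides in any tiling, and let $L\ge k\log^6L$. Up to a negligible term, the probability that $J$ distinct clusters of diameter at least $L$ meet $I$ is at most $(k\log^5L/L)^{cJ}$.
\end{lemma}

\begin{proof}
Let $I$ start at $0$, and work in a convex polygon containing $\La_{4L}$. After a rotation, $I$ is $1$-monotone, goes upwards, and no side is horizontal or vertical. Let $M$ be an even integer of order $cL/\log^2L$.

Extend $I$ to a monotone path. From each side of the polygon, sweep $M$ additional tracks of angle $0$ up to this path. They tile $I+[-M,M]$. Extend the top and bottom of this region to two ordered $i$-monotone paths, and sweep $M$ additional tracks of angle $\pi/2$ up to each of them, from the outside. No vertex of $I$ is removed. The tiling now contains the patch made of $I+[-M/2,M/2]$ with an $M\times M$ piece of $\bbZ^2$ above it and another below it. If $c$ is small, Lemma~\ref{lem:sweep} shows that the $J$ clusters still reach distance $L/4$.

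The law in this patch does not depend on its surroundings, so we may place it in the convex polygon generated by its own tracks. Sweep the tracks crossing $I$ to the upper boundary, the highest one first. What remains is a piece of $\bbZ^2$. In it, by Lemma~\ref{lem:sweep}, $J$ distinct clusters cross $\La_{M/4}\setminus\La_{Ck\log^2L}$.
\end{proof}

In particular, $\phi_\bbG$ has no infinite cluster of either type. Conditioning on large primal and dual circuits shows that it equals both the wired and the free infinite-volume measure. This proves the uniqueness in Theorem~\ref{thm:main}.

\section{The Track-Passing Lemma}\label{sec:passing}

Consider a tiling containing a box $B=\La_R(o)$ tiled by unit squares. Suppose that a track of angle $\theta\ne0,\pi/2$ runs along two sides of $B$, so that together they tile the hexagon $B+[0,1]e^{i\theta}$. Sweeping the track through $B$ turns a configuration $\omega$ into a configuration $\omega'$, in which the box is $B+e^{i\theta}$.

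We choose a nail in the box by a smooth random rule. Let $\rho=R^{1-\eps}$, where $\eps>0$ is a small constant fixed below. For a primal cluster $\sfC$, let $b(\sfC)\in\bbR^4$ list its top, bottom, left and right coordinates. Fix a smooth $\chi:\bbR^4\to[0,1]$, with derivatives of order $k\le2$ bounded by $C\rho^{-k}$, such that
\begin{itemize}
\item $\chi(b(\sfC))=1$ if $\sfC\subset\La_{R/8}$ and $\sfC$ has height at least $2\rho$;
\item $\chi(b(\sfC))=0$ unless $\sfC\subset\La_{R/4}$ and $\sfC$ has height at least $\rho$.
\end{itemize}
For a \emph{target} $x\in\bbC$, put $\chi_x(\sfC)=\chi(b(\sfC-x))$ and
\[
\Phi_x=\frac{\sum_\sfC f(\sfC)\chi_x(\sfC)}{1+\sum_\sfC\chi_x(\sfC)} .
\]
Here $f(\sfC)\in[0,1]$ is any function of the configuration outside the hexagon, of the pairing of its boundary sides by arcs of loops inside, and of the face of this pairing that contains $\sfC$. The sweep preserves all three.

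\begin{thm}[Track passing]\label{thm:pass}
If $\eps$ is small enough, there is $d(\theta)\in\bbC$ with $|d(\theta)|\le C\sin\theta$ such that, for every tiling and function $f$ as above and every $x\in\La_{R/10}(o)$,
\[
\big|\bbE\,\Phi_{x+d(\theta)}(\omega')-\bbE\,\Phi_x(\omega)\big|\le R^{-1-c}\sin\theta .
\]
\end{thm}

The factor $\sin\theta$, combined with Lemma~\ref{lem:width}, is what handles flat rhombi. We will see in Lemma~\ref{lem:zero} that $d(\theta)=0$.

\subsection{The neighbourhood of a top point}

We need a ratio limit theorem of the kind proved in \cite{Kes,GPS,Rot}. We include a proof because uniformity in $\theta$ is essential. Let $\bbH$ be as in Lemma~\ref{lem:onetrack}, with its extra track inside $\{|\Im|\le3\}$, and let $H=\{\Im\ge-5\}$. In the rest of Section~\ref{sec:passing}, clusters are primal.

A \emph{state} at scale $n$ is a boundary condition on $\La_n$ in which one class is \emph{marked} and some others are \emph{forbidden}, including all those meeting $H$. Given a state $\xi$ and $r\le n$, sample the configuration in $\La_n$, and consider the cluster of the marked class formed without the edges of $\La_r$. If it reaches $\La_r$ and avoids $H$ and the forbidden classes, we obtain a state at scale $r$: this cluster is marked, and the classes joined to $H$ or to a forbidden class are forbidden. Otherwise the state is killed. This defines sub-Markov kernels $\sfK_{n,r}$, which compose by the domain Markov property. Write $|\cdot|$ for total variation. By Lemma~\ref{lem:onetrack} and mixing,
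\begin{equation}\label{eq:upper}
|\xi\sfK_{n,r}|\le C_1(r/n)^2 .
\end{equation}

\begin{lemma}\label{lem:ratio}
For each $r\ge C$ there is a probability measure $\lambda_r$ on states at scale $r$ such that, for all $n\ge r$ and all states $\xi$ at scale $n$,
\[
\big|\,\xi\sfK_{n,r}-|\xi\sfK_{n,r}|\,\lambda_r\big|\le C(r/n)^{2+c}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: a reference measure.} Let $K$ be a large constant and $V=\La_{Kn}\setminus\La_n$. Let $\mathcal T$ be the event that exactly one cluster of $V$ crosses $V$, and that its cluster in $\La_{2Kn}\setminus\La_n$ avoids $H$ and reaches $\partial\La_{2Kn}$, on the bottom side only. On $\mathcal T$, the configuration in $V$ determines a state at scale $n$, with the crossing cluster marked. Let $\nu_n$ be the law of this state under $\phi_\bbH[\,\cdot\cap\mathcal T]$.

In $\bbZ^2$, by RSW and translation invariance, there is probability at least $c(r/Kn)^2$ that some cluster has its top in $\La_r\setminus H$, stays in $\{|\Re|\le Kn\}$ and reaches $\{\Im\le-3Kn\}$. This event has the same probability in $\bbH$. By Lemma~\ref{lem:onetrack}(iii), it occurs together with a second crossing cluster of $V$ with probability at most $C(r/n)^2K^{-2-c}$. Fixing $K$ large, we obtain
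\begin{equation}\label{eq:lower}
|\nu_n\sfK_{n,r}|\ge c(r/n)^2 .
\end{equation}

\textbf{Step 2: a minorisation.} We show that for every $\eta>0$, all $n$ large in terms of $\eta$, and every state $\xi$ at scale $8Kn$,
\begin{equation}\label{eq:minor}
\xi\sfK_{8Kn,n}\ge c_\eta\big(|\xi\sfK_{8Kn,4Kn}|-\eta\big)\,\nu_n .
\end{equation}
Let $\mathcal S$ be the event that the state survives to scale $4Kn$, with its marked class in $\{\Im\le-\tau n\}$. If it survives without this property, there is an arm from one of the boxes $\La_{\tau n}(\pm4Kn)$ to distance $n$. So $\bbP[\mathcal S]\ge|\xi\sfK_{8Kn,4Kn}|-\eta$ for small $\tau=\tau(\eta)$. For any configuration $\zeta$ in $V$, mixing gives
$\bbP[\mathcal S\cap\mathcal T\cap\zeta]\ge c\,\bbP[\mathcal S]\,\phi_\bbH[\mathcal T\cap\zeta]$.

Let $U=(\La_{4Kn}\setminus\La_{2Kn})\cap\{\Im\le-\tau n\}$, and let $U'\subset U''$ be its neighbourhoods of widths $\tau n/3$ and $2\tau n/3$. Ignore the edges of $\La_n$. On $\mathcal S\cap\mathcal T\cap\zeta$, the marked class and the crossing cluster of $\zeta$ have two properties: both are connected to $U$, and their clusters off $U'$ avoid $H$ and the forbidden classes. We retain only these properties and $\zeta$.

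Given the configuration off $U'$, the first property is increasing and the second is determined. By FKG and RSW, we may add an open circuit around $U$ in $U'$ at the cost of a factor $c_\eta$. This joins the marked class to the crossing cluster. Next, condition on $\zeta$, on the configuration in $U'$ and on the two clusters off $U'$. With probability at least $c_\eta$, no other open path crosses $U''\setminus U'$. The marked cluster then avoids $H$ and the forbidden classes, so the state at scale $n$ is the one determined by $\zeta$. This proves \eqref{eq:minor}.

\textbf{Step 3: contraction.} We use the scales $r(8K)^j$. For a measure $\mu$ on states at scale $n$, set $\mathsf m(\mu)=|\mu\sfK_{n,r}|$, $\mathsf b(\mu)=|\mu|(r/n)^2$ and $\beta=\mathsf b/\mathsf m$. Thus $\mathsf m\le C_1\mathsf b$ by \eqref{eq:upper}. Put $\hat\nu_n=\nu_n/\mathsf m(\nu_n)$. If $\mu'=\mu\sfK_{8Kn,n}$, then $\mathsf m(\mu')=\mathsf m(\mu)$. After renaming $\eta$, \eqref{eq:lower} and \eqref{eq:minor} give
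\[
\mu'\ge c_\eta\big(\mathsf b(\mu')-\eta\,\mathsf b(\mu)\big)\hat\nu_n .
\]
Applying $\mathsf m$, with $\eta=1/4$, yields $\beta(\mu')\le\beta(\mu)/4+C_2$. Call $\mu$ \emph{tame} if $\beta(\mu)\le4C_2$. Any $\mu$ with $\mathsf m(\mu)>0$ becomes tame within $C\log(2+\beta(\mu))$ steps.

If $\mu$ is tame, then $\beta(\mu')\le2C_2$, and $\eta=1/(8C_1C_2)$ gives $\mu'\ge c_3\mathsf m(\mu)\hat\nu_n$ for some $c_3\in(0,1/2]$. The remainder $\mu'-c_3\mathsf m(\mu)\hat\nu_n$ is again tame. So two tame measures at scale $r(8K)^j$ with $\mathsf m=1$ have images at scale $r$ within $2(1-c_3)^j$ of each other. Let $\lambda_r$ be the limit of such images as $j\to\infty$.

If $|\xi\sfK_{n,r}|\le(r/n)^{2+c}$, there is nothing to prove. Otherwise $\beta(\xi)\le(n/r)^c$. For small $c$, the measure becomes tame within half of the available steps, and the lemma follows.
\end{proof}

\subsection{The drift of the top}

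Return to the sweep through $B$, and put $s=\sin\theta$. By reflection, assume $\theta<\pi/2$, so that the track starts on the top and right sides of $B$. Flips that can be performed in either order involve disjoint rhombi. We may therefore perform the same sweep row by row or column by column. Write $X\lesssim Y$ for $X\le R^{C\eps}Y$, with $C$ independent of $\eps$.

If $s\le1/2$, each flip replaces one thin rhombus, with sides $1$ and $e^{i\theta}$, by another. Call a thin rhombus \emph{exceptional} if its short diagonal is closed. Given all other rhombi, this has probability at most $Cs$. A flip whose thin rhombus is not exceptional produces an exceptional one with probability at most $Cs$, whatever the configuration. The removed and created vertices are ends of these short diagonals. Hence, without exceptional rhombi, a flip changes each $b(\sfC)$ by at most $Cs$.

Give a flip the \emph{activity} $1$ if it involves an exceptional rhombus or if $s>1/2$, and activity $s$ otherwise. We have shown:
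\begin{equation}\label{eq:act}
\parbox{0.85\textwidth}{a flip changes each $b(\sfC)$ by at most $C$ times its activity, and the expected activity, given the rhombi it does not involve, is at most $Cs$.}
\end{equation}
A cluster that vanishes is given zero increments from then on.

Call a cluster \emph{relevant} if it lies in the support of $\chi_x$ or $\chi_{x+d(\theta)}$ at some time. (Only $|d(\theta)|\le C$ matters here.) Let $\calG$ be the event that neither the old nor the new box has a run of length $\log^2R$, or more than $R^{3\eps}$ clusters of height at least $\rho/2$. Its complement is negligible. On $\calG$ there are $\lesssim1$ relevant clusters, and each moves by at most $C\log^2R$, by Lemma~\ref{lem:sweep}. Given the old box, the expected total activity is at most $sR^C$, and the same holds given the new box. Therefore
\begin{equation}\label{eq:bad}
\bbE\big[\ind_{\calG^c}\cdot\text{total activity}\big]\le sR^{-k}\qquad\text{for any fixed $k$ and large $R$}.
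\end{equation}

Let $T(\sfC)$ be the top coordinate and $\Delta T(\sfC)$ its total increment. Let $g(\sfC)$ be either $\rho\,\partial\Phi_x/\partial T(\sfC)$ or $\chi_x(\sfC)$. Both are bounded, are $C/\rho$-Lipschitz in each vector $b(\sfC')$, and involve only clusters in the support of $\chi_x$. Write $g_t$ for the value at time $t$.

\begin{lemma}\label{lem:drift}
We have $\bbE[\ind_\calG\sum_{\sfC\ \mathrm{relevant}}|\Delta T(\sfC)|]\lesssim s$. If $\eps$ is small, there is $d_T=d_T(\theta)$ with $|d_T|\le Cs$ such that
\[
\Big|\bbE\sum_\sfC g_0(\sfC)\big(\Delta T(\sfC)-d_T\big)\Big|\le sR^{-c}.
\]
\end{lemma}

\begin{proof}
Sweep row by row. Group the flips into steps of two, the first of which removes a primal vertex $p_t$. For all steps near the support of $\chi_x$, the tiling seen from $p_t$ agrees up to distance $R/2$ with one fixed tiling $\bbH$. Let $Y_t(\sfC)$ be one of the following:
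\begin{itemize}
\item[(1)] $s^{-1}$ times the increment of $T(\sfC)$ at step $t$;
\item[(2)] the indicator that $\sfC$ acquires its first new vertex at step $t$.
\end{itemize}
If $Y_t(\sfC)\ne0$, then $\sfC$ comes within $O(1)$ of $p_t$, and $T(\sfC)\le\Im p_t+O(1)$. There are $O(1)$ such clusters. If one has height at least $\rho/2$, then $\calA(\ell,\rho/8)$ occurs around $p_t$, where now $\ell=\log^3R$. This event has probability $\lesssim R^{-2}$ and does not involve the flipped rhombi. By \eqref{eq:act}, the sum of $|Y_t(\sfC)|$ over steps and relevant clusters has expectation $\lesssim1$ on $\calG$. This proves the first claim.

On $\calG$, we have $|g_t-g_0|\lesssim R^{-1}$, and the variables (2) sum to $1$ for each relevant cluster. Using \eqref{eq:bad}, we see that $\sum_t\bbE\sum_\sfC g_tY_t$ equals, up to an error $\lesssim R^{-1}$,
\[
E_1(g)=s^{-1}\,\bbE\sum_\sfC g_0(\sfC)\Delta T(\sfC)\qquad\text{or}\qquad E_2(g)=\bbE\sum_\sfC g_0(\sfC),
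\]
respectively. We now show that the two quantities are proportional.

Fix $t$ and translate $p_t$ to $0$. Let $n_1=R^{1/3}$, $n_2=R^{2/3}$, and let $r$ be a small power of $R$. We discard two events. Each is bounded by arm events that do not involve the flipped rhombi, so \eqref{eq:act} applies to them.

First, suppose that $g_tY_t(\sfC)\ne0$ and $\sfC$ contains a vertex $p'\in H$ at distance $D\ge r$. There are $O(1)$ choices of $p'$ per unit of distance. The event $\calA(\ell,\min(D,\rho)/8)$ occurs around both $0$ and $p'$, and $\calA(2D,\rho/8)$ occurs if $D\le\rho/32$. By mixing, the probability is $\lesssim D^{-2}R^{-2}$. The total contribution is $\lesssim R^{-2}/r$.

Second, let $\mathcal U$ be the event that exactly one cluster of $\La_{n_2}\setminus\La_{n_1}$ crosses that annulus. By Lemma~\ref{lem:onetrack}(iii) and mixing, its complement contributes $\lesssim R^{-2-c}$.

On $\mathcal U$, only the cluster $\sfC$ containing the crossing matters. Close all edges of $\La_{n_1}$, and let $\tilde g$ be the resulting value of $g_t(\sfC)$. This operation leaves the other large clusters and the values of $f$ unchanged, and changes $b(\sfC)$ by $O(n_2)$. Replacing $g_t(\sfC)$ by $\tilde g$ therefore costs $\lesssim R^{-2}n_2/\rho$.

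The configuration off $\La_{n_1}$ determines $\mathcal U$, $\tilde g$ and a state $\xi$ at scale $n_1$, possibly killed, in which the crossing is marked. Set $Y_t$ to zero on the first discarded event. Its conditional expectation given the configuration off $\La_r$ is then a bounded function of the state at scale $r$, which vanishes if that state is killed. Let $\alpha_{1,r}$ and $\alpha_{2,r}$ be the $\lambda_r$-means of this function in the two cases. They depend only on $\theta$ and $r$. The probability that $\tilde g\ne0$ and $\xi$ is not killed is $\lesssim(n_1/R)^2$. So Lemma~\ref{lem:ratio} gives, in case $i$,
\[
\Big|\bbE\sum_\sfC g_tY_t-\alpha_{i,r}\,\bbE\big[\tilde g\,\ind_{\mathcal U}\,|\xi\sfK_{n_1,r}|\big]\Big|\lesssim R^{-2}\big(r^{-1}+R^{-c}+r^2(r/n_1)^c\big).
\]

Choose $\eta>0$, independently of $\eps$, such that the last bracket is $O(R^{-\eta})$ for $R^\eta\le r\le R^{2\eta}$. Summing over $t$, we find a number $G=G(g,r)$ with
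\[
|E_i(g)-\alpha_{i,r}G|\lesssim R^{-\eta},\qquad i=1,2 .
\]
Take $\eps$ much smaller than $\eta$. For $g=\chi_x$ we have $E_2\ge1$ by RSW, and $|E_1|\lesssim1$. Hence $\alpha_{2,r}\ne0$, and $\alpha_r=\alpha_{1,r}/\alpha_{2,r}$ satisfies $|\alpha_r|\lesssim1$. It follows that $|E_1(g)-\alpha_rE_2(g)|\le R^{-\eta/2}$ for both choices of $g$.

Using $g=\chi_x$ again, the numbers $\alpha_r$ with $R^\eta\le r\le R^{2\eta}$ differ by at most $2R^{-\eta/2}$. This holds for all large $R$. So $\alpha_r$ converges at a polynomial rate, uniformly in $\theta$, to a bounded limit. Set $d_T=s\lim_r\alpha_r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pass}]
Sweeping column by column gives Lemma~\ref{lem:drift} for the right coordinate, with a constant $d_R$. The factor $s$ is the same, since \eqref{eq:act} does not depend on the order of the flips.

Reversing time and rotating by $\pi$ turns the sweep into one of the same kind. It turns increments of the bottom into increments of the top, with the same sign. So the lemma holds for the bottom with $d_T$, and for the left with $d_R$. In these two cases $g$ is evaluated in $\omega'$, but evaluating it in $\omega$ instead costs only $\lesssim s/R$.

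Put $d(\theta)=d_R+id_T$. On $\calG$, expand $\Phi_{x+d(\theta)}(\omega')-\Phi_x(\omega)$ in the vectors $b(\sfC)$ of the relevant clusters. The linear term has expectation $O(sR^{-c}/\rho)$. The quadratic term has expectation $\lesssim sR^{-2}$, by the first claim of Lemma~\ref{lem:drift}. The event $\calG^c$ is handled by \eqref{eq:bad}. As $c$ does not depend on the small constant $\eps$, the theorem follows.
\end{proof}

\section{Universality of Homotopy Classes}\label{sec:lam}

Fix vertices $x_1,\dots,x_m$, called \textbf{punctures}. The \textbf{lamination} of a configuration is the multiset of free homotopy classes, in the sphere minus the punctures, of the oriented loops having at least two punctures on each side. When punctures move without colliding, we identify laminations by following the motion.

\begin{thm}\label{thm:lam}
There exist $a,c>0$ with the following property. Let $x_1,\dots,x_m\in\La_N$ be vertices of any tiling, at mutual distances at least $N^{1-a}$. There are a rotated and translated copy of $\bbZ^2$, and vertices $x_j'$ of it with $|x_j-x_j'|\le Cm^2$, such that the laws of the two laminations differ by at most $N^{-c}$ in total variation.
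\end{thm}

Consider compatible families $h=(h_1,\dots,h_m)$ of distinct points of $\bbR^\Theta$, with $h_1=0$. If $h$ is integer, Lemma~\ref{lem:tilings} shows that the law $F(h)$ of the lamination is the same in all tilings containing $h$. (The colour of the vertex $0$ is fixed.) Set $d(0)=d(\pi/2)=0$ and
\[
\tilde z(h_j)=\sum_\theta h_j(\theta)\big(e^{i\theta}-d(\theta)\big),\qquad
W(h)=\sum_\theta\sin\theta\,\big(\max_jh_j(\theta)-\min_jh_j(\theta)\big).
\]

A \emph{ranking} is a compatible family $\sigma$ such that $j\mapsto\sigma_j(\theta)$ is a permutation of $\{1,\dots,m\}$ for each $\theta$. Its \textbf{cone} consists of the $h$ such that $\sigma_j(\theta)<\sigma_k(\theta)$ implies $h_j(\theta)\le h_k(\theta)$. All families in a cone are compatible.

Conversely, every compatible $h$ lies in a cone. To rank the points at $\theta$, compare their $\theta$-coordinates. Break ties using the larger angles in increasing order, then the smaller angles in decreasing order. Each zero of $h_j-h_k$ thereby receives the sign of the next non-zero entry, or of the last one, so no sign change is created.

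\subsection{Moving within a cone}

\begin{lemma}\label{lem:cone}
There is $c>0$ such that the following holds for all small $a>0$ and large $N$. Let $h,h'$ be integer families in the same cone, with $m\le N^{3a}$ and $W(h),W(h')\le N^{1+3a}$. Assume that $|\tilde z(h_j)-\tilde z(h_j')|\le N^{1/2}$ for all $j$. Assume also that, for each $t\in[0,1]$, the points $(1-t)z(h_j)+tz(h'_j)$ are at mutual distances at least $N^{1-a}/2$. Then $|F(h)-F(h')|\le N^{-c}$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the ranking. Let $R=\lfloor N^{1-b}\rfloor$, with $b>0$ so small that $NR^{-1-c}\le N^{-c/2}$ for the exponent of Theorem~\ref{thm:pass}. We take $a$ much smaller than $b$ and $\eps$. Below, the punctures stay within $CmR$ of their straight-line motion, so loops counted in the lamination have diameter at least $N^{1-a}/4$.

\textbf{Step 1: making room.} Add $3R\sigma_j(0)\be_0$ to each $h_j$, in decreasing order of rank. Then add $3R\sigma_j(\pi/2)\be_{\pi/2}$ in the same way. We remain in the cone. By Lemma~\ref{lem:tilings}, each of these $2m$ moves takes place along a straight geodesic, of length at most $3mR$, in a tiling containing the other punctures. The lamination changes only if a large loop crosses this geodesic. By Lemma~\ref{lem:arm}, the total error is at most $N^{-c}$.

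\textbf{Step 2: choosing nails.} Around each shifted point, add all points obtained by changing its coordinates $0$ and $\pi/2$ by integers of size at most $R$. The resulting set is compatible. So there are tilings containing these $m$ boxes of square lattice.

Place a target $y_j$ at the centre of box $j$. Select a cluster $\sfC$ with probability $\chi_{y_j}(\sfC)/(1+\sum\chi_{y_j})$, and move puncture $j$ onto it. By RSW, the selection fails with probability at most $C(\rho/R)^2=CR^{-2\eps}$. By Lemma~\ref{lem:arm}, applied to the sides of the boxes, large loops are unlikely to enter any box. Hence the lamination around the nails has law $F(h)$ up to an error $N^{-c}$. This remains true for any targets within $R/10$ of the centres. By Lemma~\ref{lem:tilings}, its law does not depend on the tiling outside the boxes.

\textbf{Step 3: exchanging tracks.} The family $h$ is a sum of terms $(\ind_U(j)-\ind_U(1))\be_\theta$, one for each track separating the punctures, where $U$ is an upper set for the ranking at $\theta$. The same holds for $h'$. We go from $h$ to $h'$ by deleting the terms of $h$ and adding those of $h'$. In any order, this stays in the cone.

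Each operation changes $(z(h_j),\tilde z(h_j))_{j\le m}\in\bbR^{4m}$ by a vector of bounded supremum norm. The Steinitz lemma \cite{GS} states that vectors of norm at most $1$ and sum $0$ in a $D$-dimensional normed space can be ordered with all partial sums of norm at most $D$. Apply it after subtracting the mean. We obtain an order in which $z(h_j)$ and $\tilde z(h_j)$ stay within $Cm$ of their linear interpolations.

Perform each operation one box at a time, in an order that respects the ranking. A single move shifts one box by $\pm\be_\theta$, and we shift its target by $\pm d(\theta)$. The difference between centre and target thus follows $\tilde z(h_j)$, and stays below $R/10$.

If $\theta\in\{0,\pi/2\}$, one tiling contains both positions of the box, and nothing changes. Otherwise, the vertices of the hexagon of Section~\ref{sec:passing} are compatible with the other boxes, so the move is a sweep in some tiling. Given the configuration outside the hexagon and the other nails, the lamination depends only on the pairing inside and on the face containing the nail. By Theorem~\ref{thm:pass}, the probability that all selections succeed and the lamination lies in a given set changes by at most $R^{-1-c}\sin\theta$.

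These errors sum to at most $m(W(h)+W(h'))R^{-1-c}\le N^{-c}$. Finally, undo Steps 2 and 1 for $h'$.
\end{proof}

We will apply the lemma along segments of compatible real families. Such a segment is cut into pieces by the zeros of those differences $h_j(\theta)-h_k(\theta)$ that do not vanish identically. There are at most $|\Theta|m^2$ pieces, and each lies in one cone. Rounding all coordinates down preserves every cone, and changes $z$, $\tilde z$ and $W$ by $O(|\Theta|)$.

\subsection{The drift vanishes}

As in \cite{Rot}, we identify the drift through the linear distortion it would cause.

\begin{lemma}\label{lem:zero}
For every $\theta$, $d(\theta)=0$.
\end{lemma}

\begin{proof}
Choose a rational $p\in(0,1)$ small enough that both $w=pe^{i\theta}+(1-p)i$ and $\tilde w=w-p\,d(\theta)$ have positive imaginary part. Let $M$ be the real-linear map that fixes $1$ and sends $w$ to $\tilde w$. Let $\bbL$ be a bi-periodic tiling made of horizontal rows, a proportion $p$ of which have angle $\theta$ and the others angle $\pi/2$. For four distinct points $y=(y_1,\dots,y_4)$, let $P_\bbT(y)$ be the probability, in a tiling $\bbT$, that some loop separates $y_1,y_2$ from $y_3,y_4$.

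Take $y_1=0$. Within bounded distance of $Ny_j$, the tiling $\bbL$ has a vertex
$h_j=u_j\be_0+v_j(p\be_\theta+(1-p)\be_{\pi/2})$. Let $h_j'$ be the combination of $\be_0$ and $\be_{\pi/2}$ with $z(h'_j)=u_j+v_j\tilde w$. Along the segment from $h$ to $h'$, $\tilde z$ is constant. The coordinates $\theta$ and $\pi/2$ of any difference never have opposite signs, so the families are compatible. The positions $z$ move by invertible linear maps, so they stay at distances of order $N$. By Lemma~\ref{lem:cone},
$P_\bbL(Ny)-P_{\bbZ^2}(NMy)\to0$.

By (B) and RSW, we also have $P_\bbL(Ny)-P_{\bbZ^2}(Ny)\to0$. Iterating, we get
$P_{\bbZ^2}(Ny)-P_{\bbZ^2}(NM^ky)\to0$ for all $y$ and $k$.

Suppose $d(\theta)\ne0$. Then $M$ fixes $1$, has positive determinant and is not the identity. So the ratio of the singular values of $M^k$ tends to infinity. Let $y$ be a square whose image under $M^k$ is a very thin rectangle, with the image of $y_1y_2$ as a short side. By RSW, $P_{\bbZ^2}(NM^ky)$ is arbitrarily close to $1$ for large $k$ and $N$. But $P_{\bbZ^2}(Ny)\le1-c$ for every square, since a loop separating $y_2,y_3$ from $y_1,y_4$ excludes the event. This is a contradiction.
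\end{proof}

\subsection{Proof of Theorem~\ref{thm:lam}}

We now know that $\tilde z=z$. Rotate as in Lemma~\ref{lem:width}, and lift the punctures to a compatible family $h$. Then $m\le CN^{2a}$ and $W(h)\le CmN$.

Let $\varphi<\theta<\varphi'$ with $\varphi'-\varphi\le\pi/2$, and write $e^{i\theta}=\lambda e^{i\varphi}+\lambda'e^{i\varphi'}$ with $\lambda,\lambda'>0$. To \emph{split} $\theta$ is to replace $\be_\theta$ by $\lambda\be_\varphi+\lambda'\be_{\varphi'}$ in every $h_j$, with the convention $\be_\pi=-\be_0$. This preserves the points $z(h_j)$. It does not increase $W$, because $\sin\theta=\lambda\sin\varphi+\lambda'\sin\varphi'$.

Take a cone containing $h$. Each pair of punctures changes order at most once, so the ranking changes at most $\binom m2$ times as $\theta$ increases. Keep the two angles on either side of each change, together with $0$, $\pi/2$ and the largest angle. Split every other angle onto its two nearest kept neighbours. The ranking is the same at the three angles involved, so the result lies in the same cone. It uses at most $m^2+3$ angles.

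Next, remove the remaining angles other than $0$ and $\pi/2$ one by one, splitting each onto its two current neighbours. The segment from a family to its split version consists of compatible families. Indeed, along it, the $\theta$-entry of a difference shrinks to zero, while positive multiples of it are added to the adjacent entries. This does not increase the number of sign changes of the antiperiodic sequence around the circle.

We obtain a chain of at most $Cm^6$ families, in which consecutive ones share a cone and the last uses only the angles $0$ and $\pi/2$. Round them down, and apply Lemma~\ref{lem:cone} to each consecutive pair. For small $a$, the total error $Cm^6N^{-c}$ is a negative power of $N$. The last family consists of vertices of $\bbZ^2$. \qed

\section{Universality On All Isoradial Graphs}\label{sec:final}

\subsection{Large annuli are rarely crossed}

Lemma~\ref{lem:arm} controls arms starting from a geodesic. We extend it to arms starting anywhere in a box.

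\begin{prop}\label{prop:circuits}
For every $b>0$ there is $c(b)>0$ such that, for $n\ge C(b)$ and every tiling, an open path crosses $\La_{n^{1+b}}\setminus\La_n$ with probability at most $n^{-c(b)}$.
\end{prop}

\begin{proof}
Let $\tau=n^{-\beta}$, with $\beta>0$ small in terms of $b$ and of the exponents in Theorem~\ref{thm:lam}. Work in a large convex polygon. Rotate as in Lemma~\ref{lem:width} for the vertices in the disc $D$ of radius $5n$, and then slightly more, so that no side is vertical. Since $1\le|\cos\theta|+\sin\theta$, every $i$-monotone path between vertices of $D$ has at most $Cn$ sides.

Move an $i$-monotone path across the polygon one rhombus at a time. Record $O(1/\tau)$ of its positions, so that each \emph{strip} between consecutive ones has area at most $2\tau n^2$ inside $D$. The part of a recorded path between its first and last vertices in $D$ is a \emph{wall}. By Lemma~\ref{lem:arm}, no cluster of diameter at least $n^{1+b}/2$ meets a wall, except with polynomially small probability. A crossing as in the statement must then traverse $\{2n\le|z|\le4n\}$ inside a single open strip. It suffices to bound the probability of this, for one strip, by $n^{-c}$ with $c$ independent of $\beta$.

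Put $l=\tau n$. For at least half of the radii in $[5n/2,7n/2]$, the circle meets the strip in length at most $Cl$, and meets its two walls at most $C$ times. Choose at least $c/\tau$ such circles, spaced by at least $20l$, two of which are at least $n/4$ apart. We may assume that they all meet the strip.

On each circle, cover the intersection with the strip by at most $C$ arcs of length at most $Cl$. Choose them $20l$ apart, each meeting the strip, but not within $5l$ of its ends. Give each arc three punctures: at each end, a corner of a rhombus containing that end, and a vertex of a wall within distance $1$ of a point where the arc meets that wall. Call a circle \emph{bridged} if, for each of its arcs, some loop separates the three punctures of the arc from all other punctures.

On a square lattice, RSW constructions in disjoint neighbourhoods of the arcs show that at least $c/\tau$ circles are bridged, with probability at least $1-e^{-c/\tau}$. By Theorem~\ref{thm:lam}, the same holds in our tiling with probability at least $1-n^{-c}$.

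The bridging loops are distinct. All but at most two of them cross one of the two walls, since they separate two punctures on it. Cut the walls into geodesics with at most $n/\log^7n$ sides, and apply Lemma~\ref{lem:arm} with $J=\lceil\log^2n\rceil$. Each loop is the outer boundary of its own cluster. So, outside a negligible event, at most $C\log^9n$ loops of diameter at least $n/10$ cross the two walls. Some circle is therefore bridged by loops of diameter less than $n/10$. Each of these has its three punctures on its bounded side, as the other punctures are too spread out.

Replace each arc of this circle by a curve that goes from one end to the chosen corner, then inside the bridging loop to the other corner, and then to the other end. The resulting closed curve winds around $\{2n\le|z|\le4n\}$, and meets the open strip only inside the small loops. An open path traversing the annulus cannot enter these loops. So it cannot stay in the strip.
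\end{proof}

\subsection{Clusters are not thin}

Let $a$ be as in Theorem~\ref{thm:lam}, and consider the scales
\[
l_0=2N^{1-a},\qquad l_1=N^{1-3a/4},\qquad l_2=N^{1-a/2},\qquad l_3=N^{1-a/4}.
\]
Suppose that there is one puncture within $l_0/10$ of each point of $l_0\bbZ^2\cap\La_{N-2}$. Let $Q_0\subset Q\subset\La_{3N/4}$ be the images of $[-2l_2,2l_2]\times[0,l_2]$ and $[-3l_2,3l_2]\times[0,l_2]$ under a translation, possibly composed with a quarter turn.

\begin{lemma}\label{lem:thin}
Outside a negligible event, every open crossing of $Q_0$ in the short direction is connected within $Q$ to an open circuit in $Q$ that surrounds a puncture.
\end{lemma}

\begin{proof}
Consider primal vertical crossings. By Proposition~\ref{prop:circuits} and the argument after \eqref{eq:crit}, under free boundary conditions on any $\La_{l_1}(u)$, a primal circuit surrounds $\La_{10l_0}(u)$ with probability at least $1/2$.

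Fix a path $\Gamma$, and condition on it being the leftmost crossing in its cluster of $Q_0$. This reveals nothing to the right of $\Gamma$. Take $cl_2/l_1$ horizontal slabs of thickness $3l_0$, spaced by $3l_1$, in the middle half of $Q$. In each, let $u$ be a rightmost point of $\Gamma$. Some puncture of $\La_{5l_0}(u)$ lies to the right of $\Gamma$.

Since $\Gamma$ is wired, the configuration in the part of $\La_{l_1}(u)$ to its right dominates the restriction of the free measure on that box, whatever happens elsewhere. A circuit around $\La_{10l_0}(u)$ crosses $\Gamma$, and its parts to the right of $\Gamma$ form, with $\Gamma$, a circuit around the puncture. So all slabs fail with probability at most $2^{-cl_2/l_1}$.

Summing over $\Gamma$ multiplies this by the expected number of crossing clusters. That number is at most the expected length of the open diagonals meeting $Q_0$, which is $O(N^2)$ by \eqref{eq:fe}.
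\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Take as punctures the vertices nearest to $l_0\bbZ^2\cap\La_{N-2}$. By Theorem~\ref{thm:lam}, we can couple the configuration on $\bbG$ with one on a rotated square lattice so that the laminations agree with probability at least $1-N^{-c}$. Up to an error of the same form, both configurations also have the following properties. Every loop meeting $\La_{2l_3}$ stays in $\La_{N/2}$, by Proposition~\ref{prop:circuits}. The conclusion of Lemma~\ref{lem:thin} holds for all rectangles with corners in $\frac14l_2\bbZ^2$.

Join neighbouring punctures by segments, forming a grid of cells. An \emph{excursion} is an arc of a loop that has both ends in one cell, and becomes contractible in the punctured plane when closed up inside that cell.

We claim that excursions in $\La_{N/2}$ have diameter at most $100l_2$. Otherwise the excursion, and the primal and dual paths along its two sides, cross some $Q_0$ in the short direction, with $Q$ far from the cell. The winding number of the closed curve jumps by one across the arc, so it is non-zero on one of these two paths. Lemma~\ref{lem:thin} connects that path within $Q$ to a circuit around a puncture. The curve can neither cross the connection nor enter the circuit. It therefore winds around the puncture, which is a contradiction.

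A loop in $\La_{N/2}$ defines a closed walk on the cells. Its homotopy class determines the cyclic reduction of this walk, which is obtained by erasing excursions. A non-contractible loop is thus within distance $Cl_2$, as a parametrised curve, of the polygon through the cells of its reduced walk. In particular, loops surrounding at most one puncture have diameter at most $Cl_2$.

Let $\gamma\subset\La_{l_3}$ be a loop of either configuration. If it surrounds at least two punctures, the other configuration has a loop $\gamma'$ in the same class. This loop separates punctures of $\La_{2l_3}$, so it meets that box and lies in $\La_{N/2}$. Hence $\gamma$ and $\gamma'$ are within $Cl_2$ of each other. If $\gamma$ surrounds at most one puncture, it is within $Cl_2$ of any loop of the other configuration enclosed by a nearby circuit from Lemma~\ref{lem:thin}.

Choose $N$ so that $\delta=N^{-1+3a/8}$. Then $\delta l_3=N^{a/8}$ and $\delta l_2=N^{-a/8}$. So $\phi_{\delta\bbG}$ is within $C\delta^c$ of the measure on a rotated and translated copy of $\delta\sqrt2\bbZ^2$. The translation may be taken of size $O(\delta)$, and (A) removes the rotation. \qed

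\paragraph{Statement on the use of AI.} This paper was developed and written by an AI system.

\end{document}
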